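# Roots of abelian polynomials of degree at most four modulo primes and prime powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duke, Friedlander and Iwaniec, and Tóth, proved that the roots of an irreducible quadratic are equidistributed modulo primes. We prove the same for every irreducible polynomial of degree 2, 3 or 4 with abelian Galois group, such as $X^4+X^3+X^2+X+1$, and we allow the modulus to be any fixed power of the prime. This also determines the horizontal distribution of Kloosterman sums to the moduli $p^2$.

## 1. Introduction

Let $f\in\mathbb Z[X]$ be irreducible of degree at least 2, and fix integers $h\ne0$ and $k\ge1$. This paper concerns the sum
$$S_k(f,x,h)=\sum_{p\le x}\ \sum_{\substack{r \bmod p^k\\ f(r)\equiv0\ (p^k)}}e\Big(\frac{hr}{p^k}\Big),$$
where $e(t)=\exp(2\pi it)$. It has $(1+o(1))\pi(x)$ terms, so the fractions $r/p^k$ are equidistributed in $[0,1]$ exactly when it is $o(\pi(x))$ for every $h$.

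When the modulus runs over all integers, equidistribution was proved by Hooley [H64], whose argument draws its cancellation from moduli with many prime factors. For primes, Duke, Friedlander and Iwaniec [DFI] obtained $S_1(f,x,h)=o(\pi(x))$ for quadratics of negative discriminant, and Tóth [T] did so for positive discriminant. Both proofs use automorphic forms. The same estimate is conjectured for every $f$: see Kitaoka [K], and Kowalski and Soundararajan [KS, Appendix A], who also record a question of Hrushovski about cyclic Galois groups. We know of no published case with $\deg f\ge3$ or with $k\ge2$. Recent progress in higher degree, such as that of Lee [L], concerns moduli that factor conveniently.

Our main result is the following.

**Theorem 1.** *Let $f$ be irreducible of degree $2$, $3$ or $4$, with abelian Galois group. For fixed $h\ne0$ and $k\ge1$,*
$$S_k(f,x,h)\ll x\exp\big(-(\log x)^{1/3}\big).$$

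For example, the primitive fifth roots of unity are equidistributed modulo the primes $p\equiv1\pmod5$. The quadratic case applies to the Kloosterman sums $\mathrm{Kl}(a;c)=c^{-1/2}\sum^*_{y\bmod c}e((y+a\bar y)/c)$, and gives the analogue for prime powers of the horizontal Sato–Tate conjecture.

**Theorem 2.** *Let $k\ge2$ be even and let $a$ be an integer that is not a square. As $p$ runs over the primes with $(\frac ap)=1$, the numbers $\mathrm{Kl}(a;p^k)$ are equidistributed in $[-2,2]$ for the measure $dt/(\pi\sqrt{4-t^2})$.*

The sum vanishes when $(\frac ap)=-1$, so each sign occurs for a quarter of all primes.

Both theorems come from a criterion valid in any degree. Let $K\subset\mathbb C$ be Galois over $\mathbb Q$, with degree $n\ge2$, group $G$ and ring of integers $\mathcal O$. Let $\mathcal B(B)$ be the set of elements whose coordinates in a fixed basis lie in $[-B/2,B/2]$. We call a nonzero integer *$y$-friable* if every prime power dividing it is at most $y$, and we call $\omega\in\mathcal O$ $y$-friable if its norm is. For pairs $z=(\alpha,\beta)$ and $z'=(\alpha',\beta')$, put $[z,z']=\alpha\beta'-\beta\alpha'$. Consider the following property of $K$.

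**(F)** *For every $\varepsilon>0$ and all large $B$, there are $\gg_\varepsilon B^{2n}$ pairs $z\in\mathcal B(B)^2$ such that $[z,\sigma z]$ is $B^\varepsilon$-friable for every $\sigma\ne1$ in $G$.*

If $\theta\in K$ and $\mathfrak p$ is a prime of degree one and large norm $p$, write $\theta(\mathfrak p^j)$ for a rational integer congruent to $\theta$ modulo $\mathfrak p^j$. In Sections 3 and 5 we prove:

**Theorem 3.** *Suppose that $K$ satisfies* (F)*. If $\theta_1,\dots,\theta_k\in K$ and $\theta_k\notin\mathbb Q$, then*
$$\sum_{N\mathfrak p=p\le x}e\Big(\sum_{j=1}^k\frac{\theta_j(\mathfrak p^j)}{p^j}\Big)\ll x\exp\big(-(\log x)^{1/3}\big).$$

The next result is proved in Section 4.

**Theorem 4.** *Every Galois field of degree $2$, $3$ or $4$ satisfies* (F)*.*

Together these give joint equidistribution. For instance, $(r/p,r^2/p,r^3/p)$ is equidistributed modulo 1 for the primitive fifth roots of unity $r$ modulo $p$. Likewise the first $k$ digits of $\sqrt2\in\mathbb Z_p$, divided by $p$, are asymptotically independent and uniform. We expect (F) to hold for every Galois field, but we have not proved it in any degree above 4, and we do not treat fields that are not Galois.

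Along a line $u\alpha+v\beta$ in $\mathcal O$, reciprocity turns the summand into a Kloosterman fraction in $u$, whose modulus is built from $v$ and the determinants $[z,\sigma z]$. Such descriptions go back to Hooley [H78] and Heath-Brown [HB01]; see also [DMy] and [L]. The resulting sums are very short. They can be estimated by the $q$-analogue of van der Corput's method when the modulus factors well, but that happens for only a positive proportion of the lines. We get around this by showing that a single typical plane already detects the average over all ideals, so that the plane may be chosen. Bilinear sums are treated in the same way in $\mathcal O^4$. They bring in further determinants, which we make friable using theorems of Sun [Su] and of Kravitz, Kuca and Leng [KKL] on Gowers norms. The latter was applied to bilinear sums in number fields by Green and Sawhney [GS].

Throughout, $N$ is the absolute norm, $\mathbb E$ is an average, and $\|\cdot\|$ is the distance to the nearest integer. Implied constants may depend on $K$, $k$, the $\theta_j$ and any fixed parameters. If $\mathfrak m$ is a fixed fractional ideal in a field of degree $d$, we can write $\mathfrak{am}=\gamma\mathfrak c$, with $\mathfrak c$ in a finite set of integral ideals and all conjugates of $\gamma$ of size $\asymp N\mathfrak a^{1/d}$. Hence $\mathfrak{am}$ has a basis of vectors of that size, and it has $O(B^d/N\mathfrak a)$ nonzero points in $\mathcal B(B)$.

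## 2. Short sums and averages over planes

All the cancellation along lines comes from the following form of the $q$-van der Corput method of Heath-Brown [HB78]. The iteration removes one periodic factor at a time, as in Graham and Ringrose [GR] and Dartyge and Martin [DMt, Section 6].

**Lemma 1.** *Let $\ell>t\ge1$ with $\ell$ prime, and let $P$ be a real polynomial of degree $t$ with leading coefficient $b/\ell$, where $b$ is an integer prime to $\ell$. Let $W_1,\dots,W_{t-1}$ be bounded by $1$ and have periods $q_i$ prime to $\ell$. If $U\ge\ell^2$ and $U\ge\ell q_i$ for all $i$, then for any interval $I$ of length at most $U$,*
$$\sum_{w\in I}e(P(w))\prod_iW_i(w)\ll_t U\ell^{-2^{1-t}}.$$

*Proof.* For $t=1$ the sum is $O(\ell)$. For $t\ge2$, put $q=q_{t-1}$ and $V=1_I\,e(P)\prod_{i<t-1}W_i$. The sum equals $\ell^{-1}\sum_wW_{t-1}(w)\sum_{j=1}^\ell V(w+jq)$. By Cauchy–Schwarz, its square is
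$$\ll U^2/\ell+U\max_{j\ne j'}\Big|\sum_wV(w+jq)\overline{V(w+j'q)}\Big|.$$
The last sum has the original shape with $t-1$ in place of $t$, and induction applies. ∎

**Lemma 2.** *Let $\mathfrak m$ be a fixed fractional ideal in a field of degree $d$. Let $\mathfrak a$ be prime to the integer $q$, with $N\mathfrak a\le(B/Z)^d$ and $Z\ge1$. For every box $\mathcal C\subset\mathcal B(B)$ in $\mathfrak m$ and every class $a$ modulo $q\mathfrak m$,*
$$\sum_{\xi\in\mathcal C,\ \xi\equiv a}\Big(1_{\mathfrak{am}}(\xi)-\frac1{N\mathfrak a}\Big)\ll\frac{B^d}{Z\,N\mathfrak a}.$$

*Proof.* Count the points of a coset of $q\mathfrak{am}$ and of a coset of $q\mathfrak m$. The volume terms cancel, and the errors are $O((B/N\mathfrak a^{1/d})^{d-1})$. ∎

The next lemma is the one that lets us choose a plane. Let $2\le S\le T\le x$ and $B_1,\dots,B_d\in[TS^2,x]$. Put $\mathfrak B=\mathbb Z^d\cap\prod_j[-B_j/2,B_j/2]$ and $V=T^d|\mathfrak B|$. Let $\mathfrak M$ be the set of $\phi\in(\mathbb R/\mathbb Z)^d$ such that each $\phi_j$ is within $S^2/(TB_j)$ of a rational with denominator at most $S$. For a nonzero $t=(u,v)\in\mathbb Z^2$ with $|t|=\max(|u|,|v|)\le T$, put $\kappa(t)=(T\gcd(u,v)/|t|)^d$.

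**Lemma 3.** *Suppose that $g:\mathbb Z^d\to\mathbb C$ satisfies $\sum|g|^2\ll V$ and $\int_{\mathfrak M}|\hat g|^2\ll V/S$. There are numbers $0\le E_\Delta\ll1$ with*
$$\sum_{|\Delta|\le2T^2}E_\Delta\ll\frac{T^2\log x}{S}$$
*such that, for any set $\mathcal T$ of vectors $t$ as above and any $|c_t|\le1$,*
$$\mathop{\mathbb E}_{\alpha,\beta\in\mathfrak B}\Big|\sum_{t\in\mathcal T}c_t\,g(u\alpha+v\beta)\Big|^2\ll\Big(\sum_{t\in\mathcal T}\kappa(t)\Big)\Big(\sum_{t,t'\in\mathcal T}E_{\det(t,t')}\Big)^{1/2}.$$

*Proof.* Put $W_j=\lfloor B_j/(TS)\rfloor\ge S$ and let $w$ range over $\prod_j[1,W_j]$. Define
$$g_\Delta(y)=\mathbb E_w\,g(y-\Delta w),\qquad E_\Delta=S^{-1}+V^{-1}\sum|g_\Delta|^2.$$
By Cauchy–Schwarz, the asserted inequality follows if we prove, for $\Delta=uv'-u'v$, that
$$\mathbb E_{\alpha,\beta}\,g(u\alpha+v\beta)\overline{g(u'\alpha+v'\beta)}\ll(\kappa(t)\kappa(t')E_\Delta)^{1/2}.\tag{1}$$

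In each coordinate, the solutions of $u\alpha+v\beta=y$ form a progression with step $(v,-u)/\gcd(u,v)$. Hence there are $O(\kappa(t)|\mathfrak B|^2/V)$ solutions in any bounded dilate of $\mathfrak B^2$. Translate $(\alpha,\beta)$ by $(vw,-uw)$. This fixes the first argument in (1) and subtracts $\Delta w$ from the second. For each $y$, only $O(\kappa(t)|\mathfrak B|^2/(VS))$ solutions enter or leave $\mathfrak B^2$. So, by Cauchy–Schwarz, the translation changes the average by $O((\kappa(t)\kappa(t')/S)^{1/2})$. Averaging over $w$ replaces the second $g$ by $g_\Delta$, and one more application of Cauchy–Schwarz gives (1).

By Parseval, $\sum|g_\Delta|^2=\int|\hat g(\phi)|^2\,|\mathbb E_we(\Delta\phi\cdot w)|^2\,d\phi$. The set $\mathfrak M$ contributes $O(V/S)$. If $\phi\notin\mathfrak M$, Dirichlet's theorem gives $j$ and a reduced fraction with $|\phi_j-a/q|\le q^{-2}$ and $S<q\le TB_j/S^2$. Then
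$$\sum_{|\Delta|\le2T^2}\min\Big(1,\frac1{W_j\|\Delta\phi_j\|}\Big)\ll\Big(\frac{T^2}q+1\Big)\Big(1+\frac{q\log q}{W_j}\Big)\ll\frac{T^2\log x}S,$$
which proves the bound for $\sum E_\Delta$. ∎

## 3. Sums over prime ideals (Theorem 3)

### 3.1. First step: reduction to two sums

Fix a positive multiple $D$ of the discriminant of $K$ with all $D\theta_j\in\mathcal O$, and put $\Theta(X)=\sum_j\theta_jX^{-j}$. Let $\psi_p$ be the additive character of $\mathbb Q_p$ that is trivial on $\mathbb Z_p$ and equals $e$ on $\mathbb Z[1/p]$. Thus $\prod_p\psi_p(a)=e(a)$ for $a\in\mathbb Q$.

For a fractional ideal $\mathfrak a$, define $\Phi(\mathfrak a)=\prod_p\Phi_p(\mathfrak a)$ as follows.

- If no prime above $p$ occurs in $\mathfrak a$, then $\Phi_p(\mathfrak a)=1$.
- If $p\nmid D$ and exactly one prime $\mathfrak p$ above $p$ occurs, with degree one and positive exponent, then $\Phi_p(\mathfrak a)=\psi_p(\Theta(N\mathfrak a))$, evaluated in $K_{\mathfrak p}=\mathbb Q_p$.
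- Otherwise $\Phi_p(\mathfrak a)=0$.

Then $\Phi(\mathfrak p)$ is the summand in Theorem 3. Put
$$S=\exp\big((\log x)^{3/5}\big),\qquad\mathcal E=\exp\big(-(\log x)^{2/5}\big),$$
and call an integral ideal *rough* if its norm has no prime factor up to $S$.

**Lemma 4.** *For every $0<\eta\le1/2$ there is $0<\eta'\le1/10$ with the following property. Let $x^\eta\le X_i\le x$, and let $I_i\subset(X_i,2X_i]$ be intervals. Suppose that either*

*(I) there is one index $i$, and $F=\Phi(\mathfrak{da}_1)$ for an integral ideal $\mathfrak d$ with $N\mathfrak d\le x^{\eta'}$; or*

*(II) there are four indices, $X_1=X_2\le X_3=X_4$, and $F=\Phi(\mathfrak a_1\mathfrak a_3)\overline{\Phi(\mathfrak a_1\mathfrak a_4)\Phi(\mathfrak a_2\mathfrak a_3)}\Phi(\mathfrak a_2\mathfrak a_4)$.*

*Then*
$$\Sigma:=\sum_{\substack{\mathfrak a_i\ \mathrm{rough}\\ N\mathfrak a_i\in I_i}}\frac{F}{\prod_iN\mathfrak a_i}\ll\mathcal E.$$

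We first deduce Theorem 3. Let $\eta'$ correspond to $\eta=1/2$. Apply Vaughan's identity [IK, §13.4] to $\sum_{N\mathfrak a\le x}\Lambda(\mathfrak a)\Phi(\mathfrak a)$ in the monoid of rough ideals, with both parameters equal to $U=x^{\eta'/2}$.

The linear terms involve sums of $\Phi(\mathfrak{da})$ over $\mathfrak a$, with $N\mathfrak d\le U^2$. We bound them trivially when $N\mathfrak a\le x^{1/2}$, and otherwise by (I) and partial summation. Their total is $O(x\mathcal E(\log x)^{O(1)})$.

In the bilinear term both norms exceed $U$, and the coefficients are $O(\log x)$. Separate the variables by Perron's formula and split the norms dyadically. Two applications of Cauchy–Schwarz, with the weights $1/N\mathfrak a$, lead to (II) with $\eta=\eta'/2$. This term is therefore $O(x\mathcal E^{1/4}(\log x)^{O(1)})$. Theorem 3 follows on removing higher prime powers and the weight $\Lambda$.

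The rest of this section proves Lemma 4. In case (II) put $\mathfrak d=\mathcal O$. In both cases, up to complex conjugation of some factors, $F$ is a product of terms $\Phi(\mathfrak d\prod_{i\in J}\mathfrak a_i)$. Here $J=\{1\}$ in case (I), and $J$ runs over $\{1,3\},\{1,4\},\{2,3\},\{2,4\}$ in case (II). We set $F=0$ unless $N\mathfrak a_i\in I_i$ for all $i$.

### 3.2. Restriction to a plane

Put $T=x^{\eta/(10n)}$. We shall choose a large integer $s$, and after that a small $\eta'$. Exponents written $O(1)$ depend on neither. Let $Y=T^{1/s}$, and let $R$ be an odd integer with $x^{\eta'}\le R\le2x^{\eta'}$. Choose powers $B_i$ of $R$ with
$$R\le TB_i/X_i^{1/n}\le R^5,$$
and in case (II) with $B_1=B_2$ and $B_3=B_4\ge R^2B_1$. Then $T^9\le B_i\le x$. Let
$$\mathcal T=\{(u,\ell^s):\ \ell\text{ prime},\ Y/2<\ell\le Y,\ 1\le u\le T,\ \ell\nmid u\}.$$
Let $z=(z_i)$ range over tuples of pairs $z_i=(\alpha_i,\beta_i)\in\mathcal B(B_i)^2$. For $(u,v)\in\mathcal T$ put $\xi_i=u\alpha_i+v\beta_i$, which lies in $\mathcal B(2TB_i)$.

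Define $F^*(\xi)$ as the sum of $F$ over all rough $\mathfrak a_i\mid\xi_i$, and as $0$ if some $\xi_i=0$. Since $\xi_i$ has $O(\log x/\log S)$ rough prime factors, we have $|F^*-\Sigma|\le Z$ for some $Z=\exp(O((\log x)^{2/5}))$.

We apply Lemma 3 to $g=(F^*-\Sigma)/Z$, restricted to $\prod_i\mathcal B(2TB_i)$. The denominators occurring in $\mathfrak M$ are prime to every rough ideal. So Lemma 2 and partial summation give $\hat g\ll S^{O(1)}V/R$ on $\mathfrak M$; the points with some $\xi_i=0$ contribute $O(V/R)$. Since $\mathfrak M$ has measure $O(S^{O(1)}/V)$, the hypotheses of Lemma 3 hold.

On $\mathcal T$ we have $\kappa(t)\ll1$. For fixed primes $\ell\ne\ell'$, each determinant arises from $O(1)$ pairs $u,u'$. The pairs with $\ell=\ell'$ are a proportion $O(1/S)$ of all pairs. Hence
$$\mathbb E_z\big|\mathbb E_{t\in\mathcal T}F^*(\xi)-\Sigma\big|^2\ll Z^2(\log x/S)^{1/2}\ll S^{-1/3}.\tag{2}$$

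Next we remove the roughness condition by Brun's pure sieve. Let $j_0=\lfloor\log R/(n\log S)\rfloor$. Consider tuples $\mathfrak e=(\mathfrak e_i)$ of squarefree ideals composed of primes above rational primes up to $S$. Replace the indicator of roughness by the sum of $\prod_i\mu(\mathfrak e_i)$ over the $\mathfrak e_i\mid\mathfrak a_i$ with fewer than $j_0$ prime factors in total. These satisfy $N\mathfrak e_i\le R$.

The error is at most the number of such divisors with exactly $j_0$ prime factors. As $\kappa(t)\ll1$, the resulting change in $F^*(\xi)$ has mean absolute value, over $z$ and $t$,
$$\ll(O(\log\log x))^{j_0}/j_0!\ll\mathcal E^2.$$
Write $\mathfrak a_i=(\xi_i)\mathfrak k_i^{-1}$, so that $N\mathfrak k_i\le R^{O(1)}$. By (2) and Markov's inequality, all but a proportion $o(1)$ of the $z$ with no $\xi_i$ vanishing satisfy
$$\Sigma\ll\mathcal E+R^{O(1)}\max_{\mathfrak e,\mathfrak k}\Big|\mathop{\mathbb E}_{t\in\mathcal T}\ \prod_i1_{\mathfrak e_i\mathfrak k_i\mid\xi_i}\cdot F\big(((\xi_i)\mathfrak k_i^{-1})_i\big)\Big|.\tag{3}$$

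### 3.3. The choice of the plane

We ask that $z$ satisfy three further conditions. The first is:

**(a)** $[z_i,\sigma z_j]$ is $R$-friable whenever $i$ and $j$ lie in a common $J$, except when $i=j$ and $\sigma=1$.

This implies that no $\xi_i$ vanishes. In case (I), condition (a) holds for a proportion $\gg1$ of the $z$ by (F). In case (II) we also need the following lemma, whose proof is deferred to Section 5.

**Lemma 5.** *Fix integers $1\le a\le b-2$. Let $R$ be a large odd integer, and put $A=R^a$ and $B=R^b$. Suppose that $\mathcal G\subset\mathcal B(A)^2$ and $\mathcal G'\subset\mathcal B(B)^2$ have density $\gg1$. Then for a proportion $\gg1$ of $(z,z')\in\mathcal G\times\mathcal G'$, all the $[z',\sigma z]$ with $\sigma\in G$ are $R$-friable.*

Take for $\mathcal G$ and $\mathcal G'$ the sets given by (F). A bipartite graph of density $c$ has 4-cycle density at least $c^4$, so (a) holds for a proportion $\gg1$ of the $z$ in case (II) as well.

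The second condition is:

**(b)** $N\alpha_i\ge T^2$, and the numbers $\sigma(\beta_i/\alpha_i)$, for distinct pairs $(i,\sigma)$, are at mutual distance at least $T^{-1/2}$.

After rescaling the boxes, (b) can fail only where one of finitely many fixed nonzero polynomials is $o(1)$. So it holds for all but a proportion $o(1)$ of the $z$.

For the third condition, put $\mathfrak c_J=\mathfrak d\prod_{i\in J}\mathfrak k_i^{-1}$ and
$$P_J(w)=\prod_{i\in J,\,\sigma\in G}(w\,\sigma\alpha_i+\sigma\beta_i),\qquad A_J=\sum_{i\in J,\,\sigma\in G}\sigma\theta_k\operatorname*{Res}_{w=-\sigma(\beta_i/\alpha_i)}P_J(w)^{-k}.$$

**(c)** $\sum_J\pm(N\mathfrak c_J)^{-k}A_J\ne0$ for all choices of the signs and of $\mathfrak k$.

To see that (c) is typical, regard the $\sigma\alpha_i$ and $\sigma\beta_i$ as independent complex variables, and choose $\sigma$ with $\sigma\theta_k\ne\theta_k$. Let the zeros of $P_J$ indexed by $(i,1)$ and $(i,\sigma)$ approach each other. The two residues tend to infinity while their sum stays bounded, so $A_J$ is not identically zero.

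Moreover $A_J$ is homogeneous of degree $-nk$ in $z_i$ for $i\in J$, and does not involve the other $z_i$. Hence the $A_J$ are linearly independent rational functions of bounded degree. Each of the $R^{O(1)}$ combinations in (c) therefore vanishes for a proportion $O(T^{-9})$ of the $z$.

If $\eta'$ is small and $x$ is large, we can thus fix $z$ satisfying (3), (a), (b) and (c).

### 3.4. The sum along a line

Fix $\mathfrak e$ and $\mathfrak k$, and let $Q$ be the product of $D$, $N\mathfrak d$, the $N(\mathfrak e_i\mathfrak k_i)$ and the norms of all the determinants in (a). Then $Q\le x^{O(1)}$, and $Q$ is $R^{O(1)}$-friable. We discard the $O(\log x)$ primes $\ell$ that divide $Q\prod_iN\alpha_i$ or the numerator of one of the rational numbers in (c). Fix any other $\ell$, and put $v=\ell^s$.

For the moment fix $J$ as well. Put $n_0=n|J|$, and consider the $n_0$ linear polynomials
$$L_{i,\sigma}(u)=u\,\sigma\alpha_i+v\,\sigma\beta_i\qquad(i\in J,\ \sigma\in G).$$
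The resultant of any two of them is $v$ times a conjugate of a determinant in (a), so it divides $vQ$. We must study $\Phi(\mathfrak a(u))$, where $\mathfrak a(u)=\mathfrak c_J\prod_{i\in J}(L_{i,1}(u))$. Split the range of $u$ into $O(1)$ intervals. On each of them we may assume that the conditions $N\mathfrak a_i\in I_i$ hold, and that $N\mathfrak a(u)$ is the polynomial
$$m(u)=\pm N\mathfrak c_J\prod L_{i,\sigma}(u)$$
with a fixed sign.

Let $\sigma\Theta$ be obtained by applying $\sigma$ to the coefficients of $\Theta$. Define $\Omega(u)$ as the sum, over all $(i,\sigma)$, of the principal part of $(\sigma\Theta)(m(u))$ at the zero of $L_{i,\sigma}$. This function is invariant under $G$, so it belongs to $\mathbb Q(u)$. For $L=au+b$ and $L'=a'u+b'$ we have
$$\frac1{LL'}=\frac1{ab'-a'b}\Big(\frac aL-\frac{a'}{L'}\Big).$$
Repeated use of this identity shows that both $\Omega(u)$ and $\Omega(u)-(\sigma\Theta)(m(u))$ have the form
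$$\sum_L\sum_{j=1}^kc_{L,j}L(u)^{-j},\qquad c_{L,j}\in(vQ)^{-O(1)}\mathcal O.\tag{4}$$
In the second function, none of the $L_{i,\sigma}$ with this $\sigma$ occurs. Now write
$$\Phi(\mathfrak a(u))=e(\Omega(u))\prod_pW_p(u),\qquad W_p(u)=\Phi_p(\mathfrak a(u))\,\psi_p(-\Omega(u)).\tag{5}$$
We examine these factors in turn.

*The real factor.* By (b), the zeros of $m$ are at mutual distance at least $1$, and the leading coefficient of $m$ has absolute value at least $T^2R^{-O(1)}\ge T$. So $e(\Omega(u))=1+O(1/T)$, apart from the $O(1)$ integers $u$ within distance $1$ of a zero.

*Primes $p\nmid\ell Q$.* Here $W_p=1$. Indeed, fix $\mathfrak P\mid p$. If $\mathfrak P$ divides no $L(u)$, both factors of $W_p$ equal $1$. Otherwise it divides exactly one, say $L_{i,\sigma}(u)$, because the resultants are prime to $\mathfrak P$. Then $\mathfrak p=\sigma^{-1}\mathfrak P$ is the only prime above $p$ occurring in $\mathfrak a(u)$, and its decomposition group is trivial. Applying $\sigma^{-1}$ to (4), we see that $\Omega(u)-\Theta(m(u))$ is $\mathfrak p$-integral, as required.

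*Primes $p\mid Q$.* If $p^a\,\|\,Q$, then $W_p(u)$ depends only on $u$ modulo $p^{Ca}$, for a constant $C=O(1)$. To prove this, let $\nu$ be the valuation at some $\mathfrak P\mid p$, with $\nu(p)=1$. Changing $u$ modulo $p^{Ca}$ multiplies each $L(u)$ with $\nu(L(u))\le a$ by a factor congruent to $1$ modulo $p^{(C-1)a}$.

If every $L(u)$ is of this kind, the part of $\mathfrak a(u)$ above $p$ is unchanged, while $\Omega(u)$ and $\Theta(m(u))$ change by $p$-integral amounts. Otherwise the resultants show that exactly one form $L_{i,\sigma}$ has $\nu(L_{i,\sigma}(u))>a$, and this remains true after the change. The exponent of $\mathfrak p=\sigma^{-1}\mathfrak P$ in $\mathfrak a(u)$ then stays positive, and the other exponents above $p$ are unchanged. So either $W_p$ vanishes at both points, or at both it equals $\psi_p(\Theta(m(u))-\Omega(u))$, evaluated in $K_{\mathfrak p}$. In the latter case the value is unchanged by (4), in which $L_{i,\sigma}$ does not occur.

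*The prime $\ell$.* Since $\ell\nmid uQ\prod_iN\alpha_i$, we have $\Phi_\ell=1$. As $m(u)=\pm N\mathfrak c_J\,v^{n_0}P_J(u/v)$, expansion in powers of $v/u$ gives the $\ell$-adically convergent series
$$\Omega(u)=\sum_{j=1}^kv^{-n_0j}\sum_{h\ge1}A_{j,h}(v/u)^h.$$
The $A_{j,h}$ are $\ell$-integral rational numbers, and $A_{k,1}=\pm(N\mathfrak c_J)^{-k}A_J$.

We now multiply (5) over the sets $J$, conjugating where required. Put $\lambda=s(n_0k-1)\ge s$. The total factor at $\ell$ is
$$\psi_\ell\Big(\ell^{-\lambda}\sum_{h\ge1}a_hu^{-h}\Big),\qquad a_h\in\mathbb Z_\ell,\quad a_h\to0.$$
Here $\ell\mid a_h$ for $h\ge2$, and $a_1$ is a unit by (c) and the choice of $\ell$. Write $u=u_0+\ell w$ with $1\le u_0<\ell$. Taylor's formula turns this factor into $e(P(w))$, where $P$ has degree $\lambda-1$ and leading coefficient $b/\ell$, with $b\equiv\pm a_1u_0^{-\lambda}\not\equiv0\pmod\ell$.

The factors at $p\mid Q$, together with the conditions $\mathfrak e_i\mathfrak k_i\mid\xi_i$, give a product of 1-bounded functions with periods $p^{Ca}$. Each period is at most $R^{O(1)}\le T^{1/4}$, and their product is at most $x^{O(1)}$. We can therefore group them into at most $s_0$ functions with periods up to $T^{1/2}$, where $s_0$ depends only on $K$, $k$ and $\eta$.

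Choose $s=s_0+4$. Lemma 1 applies with $t=\lambda-1$ and $U=T/\ell+1$, after adding constant factors if necessary. Summing over $u_0$ and $\ell$, and bounding the discarded primes trivially, we find that the average in (3) is $O(Y^{-c})$ with $c=2^{-2nks}$. Thus $\Sigma\ll\mathcal E+R^{O(1)}Y^{-c}$. Taking $\eta'$ small enough completes the proof of Lemma 4. ∎

## 4. Fields of degree at most four (Theorem 4)

We first construct a dense set of friable elements that is well distributed in progressions.

**Lemma 6.** *Let $\mathfrak m$ be a fixed fractional ideal in a field of degree $d$, and let $\varepsilon>0$. There is $0<\delta\le1/10$ such that, for large $W$, there is a set $\mathcal A$ of ideals with the following properties.*

*(i) Each $\mathfrak a\in\mathcal A$ has $W^{d-2\delta}<N\mathfrak a\le W^{d-\delta}$, and $N\mathfrak a$ has no prime factor below $W^{3\delta}$. Moreover $\rho:=\sum_{\mathcal A}1/N\mathfrak a\asymp1$.*

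*(ii) Put $w(\xi)=\sum_{\mathcal A}1_{\mathfrak{am}}(\xi)$ for $\xi\ne0$, and $w(0)=0$. On $\mathcal B(W)$ we have $w\in\{0,1\}$, and $N(\xi\mathfrak m^{-1})$ is $W^\varepsilon$-friable when $w(\xi)=1$.*

*Proof.* Take an integer $j\ge d/\varepsilon$ and $\delta=1/(10j)$. Let $\mathcal A$ consist of the products of $j$ primes of degree one with distinct norms in $(W^{(d-2\delta)/j},W^{(d-\delta)/j}]$. The prime ideal theorem gives $\rho\asymp1$. If $\xi\in\mathfrak{am}$, the cofactor has norm $O(W^{2\delta})$, which is smaller than the norm of every prime of $\mathfrak a$. This implies (ii). ∎

By Lemma 2, $w=1$ on a positive proportion of $\mathcal B(W)$.

### 4.1. Degrees two and three

If $n=2$, then $[z,\sigma z]$ is a fixed multiple of the determinant of the coordinates of $\alpha$ and $\beta$. There are $\gg B^2$ primitive $\alpha\in\mathcal B(B)$ whose larger coordinate is at least $B/4$ in absolute value. For each of them, every integer of size at most $B^2/16$ is the determinant for some $\beta\in\mathcal B(B)$. A positive proportion of these integers are friable, and (F) follows.

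For $n\ge3$, note that $[z,\sigma z]$ is a linear function of $\alpha\wedge\beta\in\bigwedge^2\mathcal O$. It suffices to find $\gg W^n$ decomposable elements of $\bigwedge^2\mathcal O$, of size $O(W)$, for which all these functions with $\sigma\neq1$ are $W^\varepsilon$-friable. Indeed, write each element as $\alpha\wedge\beta$ with a reduced basis, so that $|\beta|\le|\alpha|$, $|\langle\alpha,\beta\rangle|\le|\beta|^2/2$ and $|\alpha||\beta|\ll W$. The number of elements with $|\beta|\le W^{1/2}/H$ is
$$\ll\sum_\beta|\beta|(W/|\beta|)^{n-1}\ll W^n/H^2.$$
For a large constant $H$, this leaves $\gg W^n$ pairs of size $O(W^{1/2})$.

If $n=3$, every element of $\bigwedge^2\mathcal O$ is decomposable. For a generator $\sigma$ of $G$, the conjugates of $[z,\sigma z]$ are the three Plücker coordinates with respect to the embeddings. So this function identifies $\bigwedge^2\mathcal O$ with a subgroup of finite index in $\mathcal O$. Since $[z,\sigma^{-1}z]=-\sigma^{-1}[z,\sigma z]$, fixed multiples of the elements given by Lemma 6 suffice.

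### 4.2. Degree four: the major arcs

For an involution $\tau\in G$, the module $\mathcal O_\tau=\{\omega\in\mathcal O:\tau\omega=-\omega\}$ is a fixed multiple of a fractional ideal of the quadratic field fixed by $\tau$. It contains $[z,\tau z]$.

Suppose first that $G=\langle\sigma\rangle$ is cyclic, and let $K_0$ be the quadratic subfield, with discriminant $d_0$. Put $\omega_1=[z,\sigma z]\in\mathcal O$ and $\omega_2=[z,\sigma^2z]\in\mathcal O_{\sigma^2}$. The Plücker relation reads $Q_1(\omega_1)+Q_2(\omega_2)=0$, with the integer-valued quadratic forms
$$Q_1(\omega)=\sqrt{d_0}\,(1-\sigma)N_{K/K_0}(\omega),\qquad Q_2(\omega)=-\sqrt{d_0}\;\omega\,\sigma\omega.$$

If instead $G=\{1,\tau_1,\tau_2,\tau_3\}$ has exponent 2, put $\omega_i=[z,\tau_iz]\in\mathcal O_{\tau_i}$. The Plücker relation now reads
$$\omega_1\,\tau_2\omega_1-\omega_2\,\tau_1\omega_2+\omega_3\,\tau_1\omega_3=0,$$
which we write as $\sum_iQ_i(\omega_i)=0$.

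In both cases each binary form $Q_i$ is a multiple of the norm form of a quadratic field. The conjugates of the $\omega_i$ are the six Plücker coordinates, so the $\omega_i$ identify $\bigwedge^2\mathcal O$ with a subgroup of finite index in the product of the modules. It therefore suffices to find $\gg W^4$ solutions of $\sum_iQ_i(\omega_i)=0$ with friable $\omega_i\in\mathcal B(W)$.

Let $w_i$ and $\rho_i$ come from Lemma 6. Let $\varphi_i$ be a smooth function with values in $[0,1]$, supported in the unit box and equal to $1$ near $0$. Put
$$V_i(\phi)=\sum_\omega\varphi_i(\omega/W)w_i(\omega)e(\phi Q_i(\omega)),$$
and let $V_i^0$ be the same sum without $w_i$. In this section let $S$ be a sufficiently small fixed power of $W$. Let $\mathfrak M$ be the set of $\phi$ within $S^2/W^2$ of a rational with denominator at most $S$, and let $\mathfrak n$ be its complement.

By Schmidt's count of sublattices of rank 2 [Sc], we have $\int_0^1\prod_iV_i^0\gg W^4$. Weyl's inequality for a nonsingular quadratic form in six variables shows that $\mathfrak n$ contributes $O(W^{4+o(1)}/S)$ to this integral. On $\mathfrak M$, Lemma 2 and partial summation bound $V_i-\rho_iV_i^0$ by $S^{O(1)}W^{-c}$ times the trivial bound, with $c>0$ independent of $S$. Hence
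$$\int_{\mathfrak M}\prod_iV_i\,d\phi=\prod_i\rho_i\int_0^1\prod_iV_i^0\,d\phi+o(W^4).$$
It remains to prove that $\int_{\mathfrak n}\prod_iV_i=o(W^4)$.

### 4.3. Degree four: the minor arcs

For each binary form $Q_i$, the divisor bound gives $\int_0^1|V_i|^2\ll W^{2+o(1)}$.

We expand $w_1$ and write each ideal of $\mathcal A$, times $\mathfrak m$, as $\gamma\mathfrak c$ in the manner of the introduction. Then $\omega_1$ is $\gamma\kappa$ with $\kappa\in\mathfrak c$, up to a fixed factor. We fix $\mathfrak c$ and a dyadic size $\Gamma$ for $\gamma$, so that $\kappa\ll W/\Gamma$. Fourier inversion separates $\gamma$ from $\kappa$ in the smooth weight at a cost of $O(1)$.

Suppose that $G$ has exponent 2. Then $Q_1(\omega_1)=m_1m_2$, where the integers $m_1\ll\Gamma^2$ and $m_2\ll(W/\Gamma)^2$ are fixed multiples of the norms of $\gamma$ and $\kappa$. Each value occurs $W^{o(1)}$ times. Vinogradov's bound for bilinear sums with $e(\phi m_1m_2)$ gives $V_1\ll W^{2+o(1)}S^{-1/2}$ on $\mathfrak n$. Cauchy–Schwarz for $V_2$ and $V_3$ finishes this case.

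Suppose that $G$ is cyclic. Then
$$\int_{\mathfrak n}V_1V_2=\sum_\omega\varphi_1(\omega/W)w_1(\omega)g(Q_1(\omega)),\qquad g(m)=\int_{\mathfrak n}V_2(\phi)e(m\phi)\,d\phi.$$
We have $\sum|g|^2\ll W^{2+o(1)}$, and $\hat g$ vanishes on $\mathfrak M$. Let $t=(u,v)$ be the coordinates of $N_{K/K_0}\kappa$ in a basis of $N_{K/K_0}\mathfrak c$. Then
$$Q_1(\gamma\kappa)=u\alpha+v\beta,$$
where the integers $\alpha,\beta\ll\Gamma^2$ depend only on $N_{K/K_0}\gamma$ and determine it. Each relative norm occurs $W^{o(1)}$ times. So we must bound
$$W^{o(1)}\sum_{|\alpha|,|\beta|\le B/2}\Big|\sum_{0<|t|\le T}c_t\,g(u\alpha+v\beta)\Big|,$$
where $|c_t|\le1$, $B\asymp\Gamma^2$, $T\asymp(W/\Gamma)^2$ and $TB\ge W^2$.

Apply Cauchy–Schwarz and then Lemma 3 with $d=1$. Here $\sum_t\kappa(t)\ll T^2\log T$, and each determinant arises from $O(T^{2+o(1)})$ pairs $t,t'$. The result is $W^{o(1)}B^2T^2S^{-1/4}$, which is $W^{4+o(1)}S^{-1/4}$. This proves Theorem 4. ∎

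### 4.4. Proof of Theorems 1 and 2

A transitive abelian group acts regularly, so a root $\theta$ of $f$ generates a Galois field $K$. For large $p$, the roots of $f$ modulo $p^k$ are the $\theta(\mathfrak p^k)$ with $N\mathfrak p=p$. Theorem 1 therefore follows from Theorems 3 and 4, with $\theta_k=h\theta$ and the other $\theta_j$ equal to $0$.

For even $k$ and $p\nmid2a$, the classical evaluation [IK, §12.3] is
$$\mathrm{Kl}(a;p^k)=\sum_{r^2\equiv a\ (p^k)}e(2r/p^k).$$
This equals $2\cos(4\pi r/p^k)$ when a root $r$ exists, so Theorem 2 follows from Theorem 1 for $X^2-a$. ∎

## 5. Friable determinants

### 5.1. Uniformity of the friable elements

We keep the notation of Lemma 5, and all limits are as $R\to\infty$. Let $M=CAB$ for a large constant $C$. Let $h$ be the indicator of the $R$-friable elements and $\rho$ its mean on $\mathcal B(M)$. Lemma 6 gives $\rho\gg1$. In this section, put $f=(h-\rho)1_{\mathcal B(M)}$.

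**Lemma 7.** *For every fixed $d\ge2$,*
$$\sum_{\omega,h_1,\dots,h_d\in\mathcal O}\ \prod_{\epsilon\in\{0,1\}^d}f\Big(\omega+\sum_i\epsilon_ih_i\Big)=o(M^{n(d+1)}).$$

We use the following theorem of Sun [Su, Theorem 1.10].

*Fix an integral basis of $\mathcal O$, integers $d\ge2$ and $\Omega_0\ge1$, and $\varepsilon>0$. There are $q$ and $C_0$ with the following property. Let $M$ be large, and let $\tilde M$ be the least prime above $\Omega_0M$. For every multiplicative $\chi:\mathcal O\to\mathbb C$ with $|\chi|\le1$, we can write $\chi1_{[1,M]^n}=\chi_s+\chi_u$ on $(\mathbb Z/\tilde M\mathbb Z)^n$, where $|\chi_s|\le1$, where $|\chi_s(\omega+qe_i)-\chi_s(\omega)|\le C_0/M$ for each basis vector $e_i$, and where $\|\chi_u\|_{U^d}\le\varepsilon$.*

*Proof of Lemma 7.* Let $\chi$ be the indicator of the nonzero elements with no prime ideal factor of norm above $R$. This function is multiplicative. Where it differs from $h$, the element is divisible by an ideal of norm $p^j>R$ with $j\ge2$. Such elements form a proportion $o(1)$ of $\mathcal B(M)$, so we may replace $h$ by $\chi$.

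We have $\chi(\omega)=\sum\mu(\mathfrak a)$, summed over the $\mathfrak a\mid\omega$ composed of primes of norm above $R$. By Mertens' theorem, $\sum1/N\mathfrak a$ over such ideals of norm $O(M^n)$ is $O(1)$, and those with $N\mathfrak a>(M/\log M)^n$ contribute $o(1)$. Lemma 2 applies to the others. It follows that the sum of $\chi-\rho$ over any box in $\mathcal B(M)$ and any class to a fixed modulus is $o(M^n)$.

By changing the signs of basis vectors, it suffices to treat the positive orthant $\mathcal P$ of $\mathcal B(M)$. Apply Sun's theorem there, with $\Omega_0$ large in terms of $d$. Put $f_0=(\chi-\rho)1_{\mathcal P}$ and $f_1=\chi_s-\rho1_{\mathcal P}$. Let $\pi$ be the uniform probability measure on $q\cdot[1,\varepsilon'M]^n$. Then
$$f_0=f_0*\pi+(f_1-f_1*\pi)+(\chi_u-\chi_u*\pi).$$
The first term is uniformly $o(1)$, by the previous paragraph. The second is bounded and has mean absolute value $O((q+C_0)\varepsilon')$, so its $U^d$ norm is at most $\varepsilon$ when $\varepsilon'$ is small. The third has $U^d$ norm at most $2\varepsilon$, by the triangle inequality. As $\varepsilon$ is arbitrary, the lemma follows. ∎

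### 5.2. Proof of Lemma 5

For a real function $f$ and finite multisets $E_1,\dots,E_s\subset\mathbb Z^n$, define the nonnegative quantity
$$\square(f;E_1,\dots,E_s)=\sum_\omega\ \mathop{\mathbb E}_{h_j^0,h_j^1\in E_j}\ \prod_{\epsilon\in\{0,1\}^s}f\Big(\omega+\sum_jh_j^{\epsilon_j}\Big).$$
Write $[\pm H]$ for the integers in $[-H,H]$. We need the following case of the concatenation theorem of Kravitz, Kuca and Leng [KKL, Theorem 1.10], a quantitative successor to work of Tao and Ziegler [TZ].

*Given $r\ge3$, $s$ and $n$, there are $t$ and $C_1$ with the following property. Let $c_j(h)=\sum_{\mathbf u}\gamma_{j,\mathbf u}h^{\mathbf u}$, for $1\le j\le s$, be multilinear polynomials of degree at most $3$ in $r$ variables, with coefficients in $\mathbb Z^n$ of size at most $V$. Suppose that $H\ge C_1\delta^{-C_1}$ and $H^4V\le M$, and that $f$ is 1-bounded and supported in a cube of side $M$. If*
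$$\mathop{\mathbb E}_{h\in[\pm H]^r}\square\big(f;c_1(h)[\pm H],\dots,c_s(h)[\pm H]\big)\ge\delta M^n,$$
*then $\square(f;E_1,\dots,E_1,\dots,E_s,\dots,E_s)\ge C_1^{-1}\delta^{C_1}M^n$. Here $E_j=\sum_{\mathbf u}\gamma_{j,\mathbf u}[\pm H^{|\mathbf u|+1}]$, and each $E_j$ is repeated $t$ times.*

Expand $\prod_\sigma h([z',\sigma z])$ by writing $h=\rho+f$. The constant term $\rho^n$ is $\gg1$. So it suffices to show, for every nonempty $G_0\subset G$, that
$$\mathbb E_{z,z'}1_{\mathcal G}(z)1_{\mathcal G'}(z')\prod_{\sigma\in G_0}f([z',\sigma z])=o(1).$$
By Cauchy–Schwarz in $z'$, this follows if $\mathbb E_{z_1,z_2\in\mathcal B(A)^2}|\Xi|=o(1)$, where
$$\Xi=\mathop{\mathbb E}_{z'\in\mathcal B(B)^2}\prod_{j=0}^sf([z',y_j])$$
and $y_0,\dots,y_s$ lists the pairs $\sigma z_1$ and $\sigma z_2$ for $\sigma\in G_0$.

Put $H=(R-1)/2$, $a_0=b-a-1$ and $D_j=[y_j,y_0]$. Fix $\varepsilon>0$ and $w\in\mathcal B(\varepsilon R^{a_0})$. Translating $z'$ by $\sum_{j\ge1}m_jwy_j$, with $|m_j|\le H$, changes $\Xi$ by $O(\varepsilon)$. After this translation, the $j$th factor does not depend on $m_j$ for $j\ge1$. Averaging over the $m_j$ and applying Cauchy–Schwarz $s$ times gives
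$$|\Xi|\le O(\varepsilon)+\Big(\mathbb E_{z'}\mathop{\mathbb E}_{m_j^0,m_j^1}\prod_{\epsilon\in\{0,1\}^s}f\Big([z',y_0]+\sum_jm_j^{\epsilon_j}wD_j\Big)\Big)^{1/2^s}.\tag{6}$$
The inner average is nonnegative for each $z'$.

Write $y_0=(\alpha,\beta)$, and let $\mathfrak g$ be the ideal generated by $\alpha$ and $\beta$. Outside a proportion $\varepsilon$ of the $y_0$, we have $N\alpha\gg_\varepsilon A^n$ and $N\mathfrak g\ll_\varepsilon1$. Two pairs $z'$ with the same value of $[z',y_0]$ differ by an element of $\mathfrak g^{-1}y_0$, whose first entry lies in $\alpha\mathfrak g^{-1}$. So each value is taken $O_\varepsilon((B/A)^n)$ times, that is, with probability $O_\varepsilon(M^{-n})$. The double average in (6) is then
$$\ll_\varepsilon M^{-n}\,\square\big(f;wD_1[\pm H],\dots,wD_s[\pm H]\big).$$
We average over $w$, and enlarge its range to $\mathcal B(R^{a_0})$ by positivity. It now suffices to prove that
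$$\mathbb E_{w,z_1,z_2}\,\square\big(f;wD_1[\pm H],\dots,wD_s[\pm H]\big)=o(M^n).\tag{7}$$

Write every coordinate of $w$, $z_1$ and $z_2$ in base $R$, with digits in $[\pm H]$. These digits are independent and uniform. Each $D_j$ is a nonzero bilinear function, either of $z_1$ and $z_2$ or of the two entries of one of them. Hence $wD_j$ is a multilinear cubic polynomial in the digits. Its coefficients are $O(R^{i_0})$, where $i_0=a+b-4$, and $H^4R^{i_0}\asymp AB$. So the concatenation theorem applies once $C$ is large.

Let $\vartheta\ne0$ be a value of the bilinear function $D_j$ at two basis vectors. The coefficients of $wD_j$ include $R^i\vartheta e_l$ for every basis vector $e_l$ of $\mathcal O$ and every $0\le i\le i_0$. A sum $\sum_{i\le i_0}R^im_i$, with independent $m_i\in[\pm H^4]$, takes each value with probability $O(R^{-i_0}H^{-4})$. This is seen by determining the $m_i$ modulo $R$ in turn, and then the last one exactly. Therefore $E_j$ takes each value with probability $O(M^{-n})$.

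With $d=st$, it follows that
$$\square(f;E_1,\dots,E_1,\dots,E_s,\dots,E_s)\ll M^{-nd}\sum_{h_1,\dots,h_d}\Big|\sum_\omega\prod_{\epsilon\in\{0,1\}^d}f\Big(\omega+\sum_i\epsilon_ih_i\Big)\Big|.$$
Only $h_i\ll M$ contribute. By Cauchy–Schwarz and Lemma 7 with $d+1$, the right side is $o(M^n)$. The concatenation theorem now gives (7). This proves Lemma 5, and completes the proof of Theorem 3. ∎
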